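\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}%
{-3ex plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Spec}{Spec}
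\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\ev}{ev}

\title{Rational connectedness for fibers of symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

Let $Y$ be a smooth complex variety of dimension $2n$ carrying an
algebraic symplectic form, and let $\pi:Y \to X$ be a projective
birational morphism. For $n=1$ the fibers of $\pi$ are points or
Dynkin configurations of projective lines. For larger $n$ they
include the Springer fibers, the punctual Hilbert schemes of surfaces
and the central fibers of quiver varieties, and their components can
be very singular. There are two ways in which such a fiber might
resemble a tree of projective lines.
\begin{enumerate}
\item Can any two points of the fiber be joined by a chain of
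rational curves?
\item Is every irreducible component of the fiber rationally
connected?
\end{enumerate}

The answer to the first question is positive. C. Hacon and
J. M\textsuperscript{c}Kernan proved this for resolutions of
arbitrary log terminal singularities (\cite{HM}). Moreover, the
components of positive dimension are uniruled by a theorem of
Y. Kawamata (\cite{Kaw}). A cone over any projective manifold has
both properties, so these results do not decide the second question.
For general crepant resolutions its answer is in fact negative, since
a cone over a plane cubic can be an exceptional divisor.

In the symplectic case there are several partial results.
J. Wierzba and J. Wi\'sniewski showed that for $n=2$ the components
are rational (\cite{WW}, see also \cite{AW}). B. Bakker and C. Lehn
proved that, for a contraction of a compact irreducible symplectic
manifold, the {\em general} fiber of each component of the
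exceptional locus is rationally connected
(\cite[Proposition 4.10]{BL}). For Springer fibers of classical
groups one can use the affine pavings of \cite{DLP}. For arbitrary
fibers, the main known restrictions are cohomological. D. Kaledin
proved that their rational cohomology is of Hodge type $(p,p)$ and is
spanned by algebraic classes (\cite{Ka1}, \cite{Ka2}). This does not
exclude, for instance, a cone over a surface of general type with
$p_g=0$.

\bigskip

We answer the second question in all dimensions, with no assumption on
the singularities of the fiber.

\begin{theorem}\label{main}
Let $Y$ be a smooth symplectic variety over $\C$, and let
$\pi:Y \to X$ be a projective birational morphism. Then for every
closed point $x \in X$, every irreducible component of $\pi^{-1}(x)$
is rationally connected.
\end{theorem}

Rational connectedness is meant in the birational sense, as a property
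of a smooth projective model. The theorem applies in particular to
birational contractions of projective hyperk\"ahler manifolds. Since
the fibers have dimension at most $n$, it shows that an irreducible
Lagrangian subvariety which is contracted to a point is rationally
connected. We do not prove that the components are rational, and we do
not address Kaledin's conjecture on their integral cohomology
(\cite[Conjecture 2.14]{Ka1}).

The proof depends on two recent theorems. C. Xu and Z. Zhuang showed
that symplectic singularities are conical (\cite{XZ}), and Y. Odaka
showed that they carry hyperk\"ahler cone metrics (\cite{Od}). Both
continue the work of Y. Namikawa and Odaka in \cite{NO}.

\bigskip

\noindent
There are four sections.
\begin{itemize}
\item In Section~1 we pass from $Y$ to its twistor deformation $\Y$,
and we present $\Y$ as a quotient by $\C^*$ of an open subset in a
symplectic cone $M$.
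\item In Section~2 we use the metric on $M$ to identify the complex
conjugate of $\Y$ with its flop, and we compute the effect of this
identification on cohomology.
\item In Section~3 we show that the equivariant quantum products of
$\Y$ and of its flop are two expansions of one rational function.
\item In Section~4 we deduce that the quantum product has no
nilpotents, and we show that a component which is not rationally
connected would produce one.
\end{itemize}

\subsection*{An outline of the argument.}
The group $T=\C^*$ acts on $\Y$, and each component of the fiber is
birational to an affine bundle over a component of the fixed locus
$\Y^T$. Suppose that a fixed component has a non-trivial maximal
rationally connected quotient. Then no connected curve of genus zero
in it meets two very general fibers of the quotient map. By
localization, the class of such a fiber can be corrected to a non-zero
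class $a$ with $a*a=0$ in the equivariant quantum cohomology of $\Y$.

Nilpotents are excluded by a positivity argument. The quantum product
is a priori a power series in a variable $q$. We show that it is
rational in $q$, and that at $q=\infty$ it becomes the quantum product
of the flop. The flop is also the complex conjugate of $\Y$. So for
$|q|=1$ the algebra has an antilinear involution. Together with the
Poincar\'e pairing it defines a Hermitian form, and this form is
positive by the Hodge--Riemann relations.

Semismallness of $\pi$ enters twice. It makes $\Y$ a small resolution,
so that the Hodge--Riemann relations apply. It also gives a dimension
estimate, by which certain virtual classes are determined by their
components of maximal dimension. These components are the same for
$\Y$ and for its flop.

Several of the ideas have been used before. Deducing semisimplicity
from a positive involution follows P.-E. Chaput, L. Manivel and
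N. Perrin (\cite{CMP}). Comparing Gromov--Witten invariants by moving
curves off the flopping locus goes back to A.-M. Li and Y. Ruan
(\cite{LR}), and for compact Calabi--Yau manifolds the invariance of
the quantum product is due to M. McLean (\cite{Mc}). Real structures
on deformations of hyperk\"ahler cones are studied in \cite{BiF}. The
decomposition of fixed stable maps in Section~4 is that of
A. Givental and J. Brown (\cite{Gi}, \cite{Br}).

\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\section{The twistor cone}

\subsection{Reduction to the conical case.}
A {\em symplectic variety} is a normal variety whose smooth part
carries a symplectic form that extends to a regular form on a
resolution. An affine symplectic variety is {\em conical} if it has a
$\C^*$-action which contracts it to a point and for which the form is
homogeneous. A tensor $\alpha$ has weight $e$ if
$t^*\alpha=t^e\alpha$, so that functions on a cone have non-negative
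weights.

\begin{lemma}\label{conical}
It suffices to prove Theorem~\ref{main} when $X$ is a conical
symplectic variety with vertex $x$, and $\pi$ is $\C^*$-equivariant.
\end{lemma}

\begin{proof}
We may assume that $X$ is normal and affine. Then it is symplectic,
and $\pi$ is crepant. By \cite[Theorem 1.2]{XZ}, the completed local
ring $\widehat O$ of $X$ at $x$ is the completion of the graded
coordinate ring $O$ of a conical symplectic variety. It remains to
algebraize $\widehat Y=Y\times_X\Spec\widehat O$. We recall the
argument (compare the appendix to \cite{Na2}).

Choose an ample line bundle $L$ on $Y$ such that
$S=\bigoplus_{k\ge0}H^0(\widehat Y,L^k)$ is generated by $S_1$. Every
$1$-form on $X_{\reg}$ extends to $Y$ (\cite{GKKP}), so every vector
field on $X$ lifts to $Y$. It lifts further to $L$ because
$H^1(Y,\OO_Y)=0$. Hence the Euler derivation of $\widehat O$ extends
to a derivation of $S$ preserving each $S_k$. This derivation acts on
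the finite-dimensional quotients of $S_k$ by powers of the maximal
ideal, and we may replace it with its semisimple part. Since $S_1$ is
torsion-free of rank one, the eigenvalues on $S_1$ are congruent modulo
$\Z$. After subtracting a multiple of the degree derivation, they are
integers.

Choose generators of $S_1$ which are eigenvectors, and let
$S'\subset S$ be the $O$-algebra that they generate. Then
$S'\otimes_O\widehat O=S$. Thus $\Proj S'\to\Spec O$ is an equivariant
projective morphism whose base change is $\widehat Y$. It is a crepant
resolution near the central fiber, and therefore everywhere.
\end{proof}

From now on we are in the situation of Lemma~\ref{conical}. We denote
the acting group by $T_0$, put $F=\pi^{-1}(x)$, and assume that
$\dim F>0$.

\subsection{Construction of the cone.}
Fix an ample line bundle $L$ on $Y$. We use its {\em twistor
deformation}, due to Kaledin and Namikawa (\cite[Section 2]{Ka2},
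\cite{Na2}; see \cite[Section 2.1]{BPW} for this formulation). It is a
smooth $T_0$-equivariant family $\Y\to\C$ with zero fiber $Y$, together
with an equivariant ample line bundle $\LL$ extending $L$. It has the
following properties.
\begin{itemize}
\item The morphism $\pi:\Y\to\X=\Spec H^0(\Y,\OO_\Y)$ is projective,
$T_0$ contracts $\X$ to a point, and all the non-zero fibers of
$\Y\to\C$ are affine.
\item The $\C^*$-torsor of $\LL$ carries a symplectic form $\Omega$
which is homogeneous under $T_0$ and invariant under the structure
group.
\end{itemize}
In particular, $\pi:\Y\to\X$ is an isomorphism in codimension one, $\X$
has canonical singularities, and the fiber over the vertex is still
$F$. Put
$$
R=\bigoplus_{k\in\Z}R_k,\qquad R_k=H^0(\Y,\LL^k),\qquad M=\Spec R .
$$
The $R_k$ are the reflexive powers of a divisorial sheaf on $\X$, so
$R$ is finitely generated by \cite{BCHM}. The grading defines an action
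of $H=\C^*$ on $M$ with quotient $\X$. Let $M^\pm\subset M$ be the
complement to the common zeros of $\bigoplus_{\pm k>0}R_k$, and put
$\Y^\pm=M^\pm/H$. Then $\Y^+=\Y$, and $M^+$ is the torsor of $\LL$.
Over $\X_{\reg}$ the three spaces $M$, $M^+$ and $M^-$ coincide.

\begin{lemma}\label{cone}
The variety $M$ is a conical symplectic variety of dimension $2n+2$,
with respect to a one-parameter subgroup of $T_0\times H$.
\end{lemma}

\begin{proof}
The variety $M$ is normal and has the same functions as $M^+$. So the
complement to $M^+$ has codimension at least two, and $\Omega$ extends
to a symplectic form on $M_{\reg}$. By \cite[Theorem 6]{Na1}, $M$ is
symplectic provided that it has canonical singularities.

Let $w$ be the valuation of a divisor on an $H$-equivariant resolution
of $M$. Write $\C(M)=\C(\X)(t)$, where $t$ has $H$-weight one. As $w$
is $H$-invariant, we have
$w(\sum f_kt^k)=\min_k(w(f_k)+kw(t))$. If $w$ were trivial on
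$\C(\X)$, it would be negative on $R_1$ or on $R_{-1}$, which is
impossible. So $w$ restricts to $m\cdot\operatorname{ord}_D$ for some
$m\ge1$ and some prime divisor $D$ over $\X$, and $w$ is monomial in
$t$ and a local equation of $D$. The form $\Omega^{n+1}$ is the product
of $dt/t$ and a generator of the canonical sheaf of $\X$. Hence the log
discrepancy of $w$ is $m$ times that of $D$, and it is at least $1$.

If two non-zero eigenfunctions of $T_0\times H$ have opposite weights,
their product is a non-zero constant. Since $\LL$ is ample on $F$, they
both lie in $R_0$, and so both are constant. Thus the weights of $R$
span a strictly convex cone, and a suitable one-parameter subgroup is
contracting.
\end{proof}

\section{Quaternionic symmetry}

\subsection{The metric.}
Let $o\in M$ be the vertex, and put $U=M_{\reg}\setminus\{o\}$. Let
$\sigma=(\sigma_1,\dots,\sigma_p)$ be generators of the ideal of
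$\Sing M$. Choose a maximal torus of automorphisms of $(M,o)$
containing $T_0\times H$. We need the following facts, which hold for
any conical symplectic variety.

\begin{theorem}[Xu--Zhuang, Odaka]\label{metric}
The torus contains a contracting real one-parameter subgroup which
consists of the dilations of a Ricci-flat K\"ahler cone metric $g$ on
$U$. The metric is invariant under the maximal compact subgroup of the
torus. Let $r$ be its radius function.
\begin{enumerate}
\item With respect to these dilations, the holomorphic volume form has
weight $\dim M$. Non-zero homogeneous $2$-forms on $M_{\reg}$ have
weight at least $2$, and those of weight $2$ are parallel.
\item The potential $r^2/2$ extends to a locally bounded
plurisubharmonic function on $M$. The function $r$ is bounded above and
below by constant multiples of a continuous proper function on $M$
vanishing only at $o$.
\item For every regular function $f$ on $M$ there exist $C$ and $a$
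such that $|df|_g\le C|\sigma|^{-a}$ on the annulus
$Q=\{1<r<2\}\subset U$.
\end{enumerate}
\end{theorem}

K-semistability of the cone and the lower bound in (i) are
\cite[Theorems 1.2 and 1.6]{XZ}. K-polystability, which gives the
metric, is the main theorem of \cite{Od}. The remaining statements are
the Bochner principle, the radius comparison and the polynomial metric
estimate of \cite[Sections 1 and 2]{Od}.

The component $\Omega_0$ of weight $2$ in $\Omega$ is $H$-invariant.
By (i) it is parallel and satisfies $\Omega_0^{n+1}=\Omega^{n+1}$.
Write $\operatorname{Re}\Omega_0=g(A\,\cdot,\cdot)$, let $I_1$ be the
complex structure, and put $I_2=A(-A^2)^{-1/2}$ and $I_3=I_1I_2$. This
is a hyperk\"ahler structure on $U$, invariant under the dilations and
under the unit circle $H_c\subset H$. Let $\omega_1,\omega_2,\omega_3$
be its K\"ahler forms. The holomorphic form $\omega_2+i\omega_3$ is
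homogeneous of weight $2$, hence algebraic. {\em From now on $\Omega$
denotes this form.}

Put $E=r\partial_r$ and $\xi_a=I_aE$. As on any hyperk\"ahler cone, the
$\xi_a$ are orthogonal Killing fields of length $r$ which preserve $r$
and span a Lie algebra $\mathfrak{su}(2)$. The flow of $\xi_a$ for time
$t$ fixes $\omega_a$ and rotates the other two forms through the angle
$2t$. The flow of $\xi_1$ lies in the torus, so it is complete.

\subsection{Integrating the rotations.}
The metric is incomplete, so the flow of $\xi_2$ requires an argument.
An action of $SU(2)$ is constructed under additional hypotheses in
\cite[Theorem 6.16]{NO}, and quaternionic symmetry is discussed further
in \cite{Od}. We prove directly the statement that we need.

\begin{lemma}\label{energy}
The function $u=\log|\sigma|^2$ satisfies
$\int_{Q\cap\{u>-\tau\}}|\nabla u|^2=o(\tau)$ as $\tau\to\infty$.
\end{lemma}

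\begin{proof}
Let $\varpi=\omega_1^{2n+1}$, regarded as a closed positive current on
$M$ in the sense of Bedford and Taylor (\cite{BT}). By the Crofton
formula, $dd^cu$ is an average of the currents of integration over the
divisors of linear combinations of the $\sigma_i$. On such a divisor,
$\varpi$ is the Monge--Amp\`ere measure of a locally bounded potential.
It puts no mass on $\Sing M$, which has codimension at least two in
$M$. Hence the measure $dd^cu\wedge\varpi$ puts no mass on $\Sing M$.

Choose a smooth convex function $\chi$ which is constant for $t\le-2$,
equals $t$ for $t\ge1$, and has $\chi''>0$ on $[-1,0]$. The functions
$v_\tau=\chi(u+\tau)-\tau$ decrease to $u$, and
$$
dd^cv_\tau=\chi''(u+\tau)\,du\wedge d^cu+\chi'(u+\tau)\,dd^cu .
$$
Multiply by $\psi\varpi$, where $\psi\ge0$ is a compactly supported
smooth function on $M$ equal to $1$ on $Q$, and integrate. The
left-hand side tends to $\int_M\psi\,dd^cu\wedge\varpi$. The last term
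tends to the integral of the same measure over $M_{\reg}$, which is the
same number. Therefore the integral of $|\nabla u|^2$ over
$Q\cap\{-\tau-1\le u\le-\tau\}$ tends to zero. Summing over integers
$\tau$ gives the claim.
\end{proof}

\begin{lemma}\label{leaves}
For almost every $y\in U$, the leaf through $y$ of the foliation
spanned by $\xi_1,\xi_2,\xi_3$ is a quotient of $SU(2)$ by a finite
subgroup.
\end{lemma}

\begin{proof}
By homogeneity it suffices to consider $y\in Q$. For
$w=(w_2,w_3)\in\R^2$, let $y\cdot w$ be the image of $y$ under the time
one flow of $w_2\xi_2+w_3\xi_3$. Let $\rho(y)$ be the radius of the
largest open disc centered at $0$ on which $y\cdot w$ is defined. The
derivative of $w\mapsto y\cdot w$ is bounded uniformly in $y$ for
bounded $w$, since it can be computed in $SU(2)$. For fixed $w$, the
map $y\mapsto y\cdot w$ is injective and volume-preserving on its
domain.

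We claim that $\rho=\infty$ almost everywhere. Otherwise $\rho$ is
bounded on some compact set $K\subset Q$ of positive volume. There is
a $\rho_0>0$ such that $\rho(y)\ge2\rho_0$ and $u(y\cdot w)\ge-C$ for
all $y\in K$ and $|w|\le\rho_0$. Here and below $C$ denotes positive
constants independent of $y\in K$ and of $\tau$.

For $y\in K$ there is a point $w_0$ with $|w_0|=\rho(y)$ such that
$y\cdot tw_0$ leaves every compact subset of $U$ as $t\to1$. By
Theorem~\ref{metric}~(ii), $\sigma$ tends to zero along this path. By
Theorem~\ref{metric}~(iii), the function $e^{\kappa u}$ has bounded
gradient on $Q$ for large $\kappa$. Hence
$$
e^{\kappa u(y\cdot w)}\le C|w-w_0|\qquad\text{for }|w|<\rho(y).
$$
So the function $v(w)=\max(u(y\cdot w),-\tau)$ equals $-\tau$ within
distance $e^{-\kappa\tau}/C$ from $w_0$. Consider a segment from $w_0$
to a point of the disc $|w|\le\rho_0$, and let $s$ be the distance to
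$w_0$. The Cauchy--Schwarz inequality on this segment gives
$$
(\tau-C)^2\le(\kappa\tau+C)\int|\nabla v|^2\,s\,ds .
$$
The directions of these segments fill an angle which is bounded below.
Thus $\int_{|w|<\rho(y)}|\nabla v|^2\ge\tau/C$ for large $\tau$.
Integrating over $y\in K$ and changing the order of integration, we get
$\int_{Q\cap\{u>-\tau\}}|\nabla u|^2\ge\tau/C$. This contradicts
Lemma~\ref{energy}.

Now assume that $\rho(y)=\infty$. The leaf through $y$ is locally
isometric to $SU(2)$, and its geodesics are the trajectories of
constant linear combinations of the $\xi_a$. Every one-parameter
subgroup of $SU(2)$ can be written as
$\exp(w_2(t)\xi_2+w_3(t)\xi_3)$ followed by $\exp(\theta(t)\xi_1)$, with
smooth $w$ and $\theta$. Indeed, either it is horizontal for the Hopf
fibration, or its image in $S^2$ avoids the point antipodal to the
starting one. Since $\xi_1$ is complete, all geodesics of the leaf
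issuing from $y$ are defined for all time. The leaf is therefore
complete by the Hopf--Rinow theorem, and it is covered by $SU(2)$.
\end{proof}

\begin{prop}\label{rotation}
The dilations extend to an algebraic action of $T=\C^*$ on $M$. There
is a continuous family of $H_c$-equivariant maps $\varphi_t:U\to M$,
$t\in\R$, which agrees with the flow of $\xi_2$ on a dense subset. The
map $\varphi_{\pi/2}$ extends to an antiholomorphic automorphism $c$ of
$M$, given by an antilinear automorphism of $R$, such that
$$
c(ty)=\bar t\,c(y),\qquad c(hy)=\bar h^{-1}c(y)\qquad(t\in T,\ h\in H).
$$
\end{prop}

\begin{proof}
Let $f\in R$ be non-zero and homogeneous of weight $d$ under the
dilations. Then $\xi_1f=idf$, and $(\xi_2+i\xi_3)f=0$ because
$\xi_2+i\xi_3$ has type $(0,1)$. On a compact leaf, $f$ is therefore
either zero or an extremal vector of a finite-dimensional
representation of $SU(2)$. Such leaves are dense by
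Lemma~\ref{leaves}. Hence $d$ is an integer, and
$(\xi_2-i\xi_3)^{d+1}f=0$ on all of $U$.

The first fact gives the action of $T$. The second shows that $f$ lies
in a finite-dimensional space of smooth functions on $U$ stable under
the $\xi_a$. So $e^{t\xi_2}f$ is a well-defined smooth function on
$\R\times U$. Applying this to generators of $R$, we obtain smooth maps
$\varphi_t$ from $U$ to an affine space containing $M$. They agree with
the flow on the compact leaves. By continuity, they take values in $M$
and commute with $H_c$ and with the dilations.

The flow for time $\pi/2$ reverses $I_1$. Therefore
$\overline{f\circ\varphi_{\pi/2}}$ is holomorphic on $U$. It has the
same $T$-weight as $f$, and the opposite $H$-weight if $f\in R_k$. By
normality and homogeneity it lies in $R$. This defines $c$, and $c$ is
invertible because $c^2=-1\in T$.
\end{proof}

The group $T$ commutes with $H$, so it acts on $\X$, on $\Y^\pm$ and on
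$\LL$. We will have no further use for $T_0$.

\subsection{The two resolutions.}
The map $c$ exchanges $M^+$ and $M^-$. Thus $M^-$ is smooth, $H$ acts
on it freely, and $c$ induces an antiholomorphic isomorphism
$\Y^+\to\Y^-$ of smooth varieties. The torsor $M^-$ defines a line
bundle on $\Y^-$ which agrees with $\LL$ over $\X_{\reg}$. We denote it
by $\LL$ as well; its inverse is ample. The contraction of
$\Omega^{n+1}$ with the generator of $H$ is a nowhere vanishing volume
form of weight $2n+2$ on $\Y^\pm$.

Cohomology is taken with real coefficients. A resolution $\Y\to\X$ is
{\em small} if the complement to the diagonal in $\Y\times_\X\Y$ has
dimension less than $\dim\Y$.

\begin{prop}\label{two}
\begin{enumerate}
\item The maps $\pi^\pm:\Y^\pm\to\X$ are small resolutions with fibers
of dimension at most $n$. They are isomorphisms over $\X_{\reg}$.
\item Let $S$ be a connected stratum of the stratification of
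$\Sing\X$ by iterated singular loci. Then $\dim S=2m\le2n-2$, and the
Hamiltonian vector fields of functions on $\X$ span the tangent bundle
of $S$. Every equivariant resolution of $\overline S$ carries a regular
form of top degree and of weight $2m$ which has no zeros on $S$.
\item The map $c$ acts trivially on the intersection cohomology
$IH^*(\X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta$ be the generator of $H_c$, and put
$\mu_a=\frac12\omega_a(E,\eta)$. Then $\lambda=\mu_2+i\mu_3$ is a
moment map for $H$ with respect to $\Omega$. It is a regular function
of weight $2$ on $\X$, and it is smooth as a map $\Y\to\C$ because $H$
acts freely on $M^+$.

The Hamiltonian field of $\lambda$ vanishes on the fixed locus $M^H$.
Since $M$ has finitely many symplectic leaves
(\cite[Theorem 2.3]{Ka1}), $\lambda$ takes finitely many values on
$M^H$. By homogeneity it vanishes there. The closure of any $H$-orbit
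outside $M^+\cap M^-$ meets $M^H$. Hence
$\{\lambda\ne0\}\subset M^+\cap M^-$, the orbits in this set are
closed, and $\pi^\pm$ are isomorphisms over $\{\lambda\neq0\}$.

Let $Y'\subset\Y$ and $X'\subset\X$ be the zero fibers of $\lambda$.
The variety $Y'$ is smooth and symplectic, being a Hamiltonian
reduction. The map $Y'\to X'$ is birational because $\pi^+$ is an
isomorphism in codimension one, and $X'$ is normal because
$H^1(\Y,\OO_\Y)=0$. So $Y'\to X'$ is a symplectic resolution. It is
semismall, that is, $\dim Y'\times_{X'}Y'=2n$
(\cite[Lemma 2.11]{Ka1}). This proves (i) for $\pi^+$, and we apply $c$
to get it for $\pi^-$.

Both $\Sing\X$ and $\Sing X'$ are equal to the locus over which the
fibers of $\pi^+$ have positive dimension. By \cite[Theorem 2.3]{Ka1},
the strata $S$ are symplectic leaves of $X'$, and the normalizations of
their closures are symplectic varieties. The symplectic form on $S$ has
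weight $2$, and its top power is the form required in (ii).

For (iii), let $Y_1\subset\X_{\reg}$ be the fiber $\lambda=1$. It is
preserved by $c$, since $\lambda\circ c=\bar\lambda$. The restriction
map $IH^*(\X)=H^*(\Y)\to H^*(Y_1)$ is an isomorphism, as it is for any
smooth equivariant map from a smooth semiprojective variety onto a line
of positive weight (\cite[Section 1.3]{HR}). So it suffices to show
that $c$ is homotopic to the identity on $Y_1$.

Up to a constant factor, $\mu_1$ is the derivative of $r^2$ along
$I_1\eta$. If $\lambda(y)=1$, the function $s\mapsto r^2(e^sy)$ on
$\R\subset\operatorname{Lie}H$ is strictly convex. It is proper because
the orbit is closed. Hence it has a unique critical point, and this
point depends continuously on $y$. Therefore $Y_1$ is homeomorphic to
$Y_1^\sharp/H_c$, where
$$
Y_1^\sharp=\{y\in U\mid\mu_1(y)=\mu_3(y)=0,\ \mu_2(y)=1\}.
$$
The flow of $\xi_2$ preserves $\mu_2$ and rotates the pair
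$(\mu_1,\mu_3)$. By continuity, $\lambda\circ\varphi_t=1$ on
$Y_1^\sharp$. The maps $\varphi_t$ with $0\le t\le\pi/2$ descend to the
required homotopy.
\end{proof}

\subsection{The Hodge--Riemann relations.}
By smallness, there are canonical equivariant isomorphisms
\begin{equation}\label{ic}
R\pi^+_*\R\cong IC_\X\cong R\pi^-_*\R ,
\end{equation}
where $IC_\X$ is normalized to be the constant sheaf on $\X_{\reg}$.
We use them to identify $H_T^*(\Y^\pm)$ with $IH^*_T(\X)$. Let $\hbar$
be the equivariant Chern class of the standard character of $T$. The
$\R[\hbar]$-module $H_T^*(\Y)$ is free, and its reduction modulo
$\hbar$ is $H^*(\Y)=H^*(F)$ (\cite[Proposition 2.1]{Ir}). Put
$$
\VV=H^*_T(\Y)/(\hbar-1),\qquad(a,b)=\int_\Y a\cup b,
$$
where the integral is defined by localization.

\begin{prop}\label{hr}
The cohomology $H_T^*(\Y)$ is concentrated in even degrees. The operator
equal to $(-1)^ic^*$ on $H_T^{2i}(\Y)$ induces an involution $\iota$
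of $\VV$, and the bilinear form $(a,\iota b)$ is symmetric and positive
definite.
\end{prop}

\begin{proof}
The proper orbifold $\widetilde P=[(\Y\setminus F)/T]$ has dimension
$2n$ and is small over the projective variety $P=\Proj\OO(\X)$. So
$H^*(\widetilde P)=IH^*(P)$, and $\hbar$ restricts to an ample class
$\ell$ on $P$. Since $F$ has codimension at least $n+1$ in $\Y$, the
restriction map $H^i_T(\Y)\to IH^i(P)$ is an isomorphism for $i\le2n$.
Localization on the compactification of $\Y$ by the divisor
$\widetilde P$ at infinity gives
\begin{equation}\label{residue}
\int_\Y a=\hbar^{\,i-2n-1}\int_{\widetilde P}a\,\ell^{\,2n-i},
\qquad a\in H_T^{2i}(\Y),\quad i\le2n .
\end{equation}

The hard Lefschetz theorem and the Hodge--Riemann relations hold for
$\ell$ on $IH^*(P)$ (see \cite{dCM}). For $i\le2n$, let
$\Prim^i\subset H^i_T(\Y)$ be the primitive subspace. It maps
isomorphically onto $H^i(\Y)$. As $H^i(F)=0$ for $i>2n$, we obtain
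$H_T^*(\Y)=\bigoplus_i\Prim^i[\hbar]$.

Since $c^*\hbar=-\hbar$, the operator $c^*$ preserves each $\Prim^i$.
It is the identity there by Proposition~\ref{two}~(iii). But $c$ is an
antiholomorphic automorphism of $P$, so $c^*$ exchanges the Hodge types
$(p,q)$ and $(q,p)$. Hence $\Prim^i=0$ for odd $i$, and $\Prim^{2i}$
has type $(i,i)$. Thus $\VV=\bigoplus_i\Prim^{2i}$, and $\iota=(-1)^i$
on $\Prim^{2i}$. By \eqref{residue} and primitivity the summands are
orthogonal. On $\Prim^{2i}$ the form $(a,\iota b)$ equals
$(-1)^i\int_{\widetilde P}ab\,\ell^{2n-2i}$, which is positive
definite.
\end{proof}

\section{Counting sections}

\subsection{The quantum product.}
Let $*^\pm$ be the small $T$-equivariant quantum product of $\Y^\pm$ at
$\hbar=1$, where a curve of $\LL$-degree $d$ is counted with weight
$q^d$. These are commutative associative products on $\VV[[q]]$ and on
$\VV[[q^{-1}]]$ respectively. This section is devoted to the following
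statement.

\begin{prop}\label{flop}
There is a product $*_q$ on $\VV\otimes\R(q)$ whose expansions at $q=0$
and at $q=\infty$ are $*^+$ and $*^-$.
\end{prop}

All the curves that contribute to $*^\pm$ lie in the exceptional loci,
so they cannot be compared directly. We count sections of a twisted
bundle instead. For a $T$-variety $V$, let $V^{\tw}\to\PP^1$ be the
quotient of $(\C^2\setminus0)\times V$ by the action
$s\cdot(z,v)=(sz,s^nv)$ of $\C^*$. A function of weight $e$ on $V$
takes sections of $V^{\tw}$ to sections of $\OO(ne)$.

Let $\MM^\pm_d$ be the moduli stack of stable maps of genus zero to
$(\Y^\pm)^{\tw}$ which have degree one over $\PP^1$, have degree $d$
with respect to $\LL^{\tw}$, and carry three marked points lying over
$0$, $1$ and $\infty$. Since the volume form has weight $2n+2$, its
virtual dimension is
$$
N_0=2n+1+n(2n+2)
$$
for every $d$. Using localization, define
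$$
\Theta^\pm(a_1,a_2,a_3)=\sum_dq^d\int_{[\MM^\pm_d]^{\vir}}
\ev^*(a_1\otimes a_2\otimes a_3)\in\R((q^{\pm1})).
$$
The {\em Seidel element} $\Sigma^\pm$ of the twist is defined by
$(a,\Sigma^\pm)=\Theta^\pm(a,1,1)$. It is invertible for $*^\pm$, and
its inverse is the Seidel element of the opposite twist. (See
\cite[Theorem 3.14, Corollary 3.16 and Section 3.4]{Ir}. The
localization proof given there applies to both signs of the twist once
$\hbar$ is inverted, as in \cite[Remark 3.10]{Ir}.) Moving the three
points of $\PP^1$ together and applying the splitting axiom, one gets
\begin{equation}\label{seidel}
\Theta^\pm(a_1,a_2,a_3)=(a_1*^\pm a_2*^\pm a_3,\Sigma^\pm).
\end{equation}
In these formulas the pairing is that of $\Y^\pm$. We will show that
$\Theta^+$ and $\Theta^-$ are one and the same Laurent polynomial.

\subsection{A deformation of the twisted bundle.}
Choose generators $\zeta_1,\dots,\zeta_l$ of the $\OO(\X)$-module of
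$H$-invariant derivations of $R$, homogeneous of $T$-weights
$e_1,\dots,e_l$. Write $[\zeta_j,\zeta_i]=\sum_k\gamma_{ji}^k\zeta_k$
with homogeneous $\gamma^k_{ji}\in\OO(\X)$. The $\zeta_i$ act on $\X$,
on $\Y^\pm$ and on $\LL$, and they span the tangent bundle of
$\X_{\reg}$. Like all vector fields, they preserve the iterated
singular loci. By Proposition~\ref{two}~(ii) they span the tangent
bundle of every stratum $S\subset\Sing\X$. Both they and the action of
$T$ lift to the functorial resolution of $\overline S$
(\cite[Chapter 3]{Ko2}).

By a {\em model} we mean either $\Y^+$, or $\Y^-$, or the functorial
resolution of some $\overline S$. The {\em open stratum} of a model is
$\X_{\reg}$ in the first two cases and $S$ in the third.

Put $\E=\bigoplus_i\OO(-ne_i)$. For every model $V$, the $\zeta_i$
define a map $\zeta$ from the pullback of $\E$ to the vertical tangent
bundle $T_V$ of $V^{\tw}$. Let $B$ be a finite-dimensional complex
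space of smooth $\E$-valued $(0,1)$-forms on $\PP^1$, compatible with
the decomposition of $\E$. Define a new complex structure on
$V^{\tw}\times B$ as follows. Keep the antiholomorphic tangent vectors
along $V$ and along $B$, and over $b\in B$ replace $\partial_{\bar z}$
with
$$
\partial_{\bar z}+\zeta\bigl(b(\partial_{\bar z})\bigr),
$$
where $z$ is a local coordinate on $\PP^1$. This structure is
integrable, because the added term is holomorphic along $V\times B$ and
$\PP^1$ has dimension one. We obtain a holomorphic family of manifolds
$V^{\tw}_b\to\PP^1$ with the same fibers as $V^{\tw}$. The family is
$T$-equivariant, with $T$ acting on the $i$-th summand of $B$ by
$t^{-e_i}$. A section $s$ of $V^{\tw}_b$ is holomorphic if and only if
$\bar\partial s=\zeta(b)(s)$.

The same construction deforms $\LL^{\tw}$. It also applies to $\X$:
embed $\X$ equivariantly into an affine space and extend the $\zeta_i$
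to homogeneous vector fields. They preserve the ideal of $\X$, so
$\X^{\tw}\times B$ remains an analytic subspace. The same is true for
the closures of the strata, and the maps from the models remain
holomorphic.

We choose $B$ as follows. Take two disjoint closed discs
$D_1,D_2\subset\PP^1$ which avoid $0,1,\infty$, and cover $\PP^1$ by
compact sets $K_1,K_2$ with $K_j\cap D_j=\emptyset$. Let
$B=B_1\oplus B_2$, where $B_j$ consists of forms supported in $D_j$ and
\begin{equation}\label{onto}
B_j\longrightarrow H^1(\PP^1,\E(-\Delta))\quad\text{is onto}
\end{equation}
for $\Delta=[0]+[1]+[\infty]$ and for all $\Delta=[p]$ with $p\in K_j$.
Such spaces exist. Indeed, by Serre duality the forms supported in any
disc span $H^1$, and surjectivity is an open condition on $p$.

Let $\N$ be the complex space of pairs $(b,s)$, where $b\in B$ and $s$
is a holomorphic section of $\X_b^{\tw}$. Its fiber $\N_0$ over $b=0$
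is an affine cone, which $T$ contracts to the vertex section. We call
this point the {\em origin} of $\N$. Every $T$-invariant neighborhood
of the origin contains $\N_0$.

\begin{lemma}\label{unobstructed}
After replacing $\N$ with a $T$-invariant neighborhood of the origin,
the following holds for every model $V$. Consider the pairs
$(b,\tilde s)$, where $\tilde s$ is a holomorphic section of
$V_b^{\tw}$ which meets the open stratum and projects to a point of
$\N$. These pairs are unobstructed and form a complex manifold of local
dimension $\dim B+\chi(\tilde s^*T_V)$. The evaluation map to $V^3$ at
$(0,1,\infty)$ is a submersion, and so is the evaluation map to $V$ at
any one point of $\PP^1$.
\end{lemma}

\begin{proof}
It suffices to show that $B_j\to H^1(\tilde s^*T_V(-\Delta))$ is onto
for all $j$ and $\Delta$ as in \eqref{onto}. Let $s$ be the projection
of $\tilde s$. The holomorphic structure on $\tilde s^*T_V$ is the
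linearization of $\bar\partial-\zeta(b)$, so it acts by
$$
\sum_iu_i\zeta_i\longmapsto\sum_i(\bar\partial u_i)\zeta_i
+\sum_{i,j}b_ju_i[\zeta_j,\zeta_i].
$$
Let $\E_{b,s}$ be the bundle $\E$ with the operator $\bar\partial$
modified by the matrix $\sum_jb_j\gamma_{ji}^k(s)$. Then
$\zeta:\E_{b,s}\to\tilde s^*T_V$ is holomorphic. It is generically
surjective, so it is surjective on $H^1$ after any twist. If $(b,s)$ is
close to the origin, the modification is uniformly small. By
compactness of the $K_j$, condition \eqref{onto} then holds for
$\E_{b,s}$. This proves the claim over a neighborhood of the origin,
and hence over the union of its translates by $T$.
\end{proof}

We also remove from $\N$ the irreducible components which do not
contain the origin. Finitely many components remain.

\subsection{The dimension estimate.}
Put $N=N_0+\dim B$. Let $\N^\circ\subset\N$ be the Zariski open subset
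of sections which lie entirely in $\X_{\reg}$. By
Lemma~\ref{unobstructed} it is a manifold of pure dimension $N$, and it
has finitely many connected components. Let $\N^\circ_d$ be the union
of the components on which the section has $\LL$-degree $d$.

Evaluation at $(0,1,\infty)$ gives a map $\epsilon:\N\to\X^3$. Put
$$
W^\pm=\N\times_{\X^3}(\Y^\pm)^3,
$$
and let $p^\pm:W^\pm\to\N$ be the projection. It is an isomorphism over
$\N^\circ$.

\begin{lemma}\label{dimension}
The complement $W^\pm\setminus\N^\circ$ has dimension less than $N$.
\end{lemma}

\begin{proof}
The general point of a section $s$ lies either in $\X_{\reg}$ or in a
stratum $S$. By properness, $s$ lifts uniquely to a section $\tilde s$
of the corresponding model. The lifts form countably many manifolds,
and it suffices to bound the part of $W^\pm\setminus\N^\circ$ lying
over each of them.

Suppose first that the model is $\Y^\pm$. We have to count the
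collections $(b,\tilde s,y_0,y_1,y_\infty)$ in which $y_j$ and
$\tilde s(j)$ have the same image in $\X$. The pairs $(b,\tilde s)$
form a manifold of dimension $N$ which maps submersively to
$(\Y^\pm)^3$. By smallness, the collections with $y_j\ne\tilde s(j)$
for some $j$ have dimension less than $N$. Any other collection outside
$\N^\circ$ is determined by a pair $(b,\tilde s)$ such that $\tilde s$
meets the exceptional locus. This locus has codimension at least two.
By Lemma~\ref{unobstructed}, meeting it over a given point of $\PP^1$
is a condition of codimension at least two. So meeting it at all is a
condition of codimension at least one.

Suppose now that the model $V$ resolves $\overline S$, where
$\dim S=2m\le2n-2$. The form of Proposition~\ref{two}~(ii) is a nowhere
vanishing section of $\det T_V^*\otimes\OO(2mn)$ over $S$. To use it
when $b\neq0$, note that its divisor is preserved by the $\zeta_i$.
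Indeed, the form generates the canonical sheaf of the normalization of
$\overline S$, so its Lie derivative along $\zeta_i$ is its product
with a regular function. Hence this divisor remains an effective
holomorphic divisor in $V_b^{\tw}$. It does not contain $\tilde s$, so
$\deg\tilde s^*T_V\le2mn$ and $\chi(\tilde s^*T_V)\le2m(n+1)$. Each of
the three points $y_j$ moves in a fiber of dimension at most $n$. The
total dimension is therefore at most
$$
\dim B+(2n-2)(n+1)+3n=N-n-3 .\qedhere
$$
\end{proof}

\subsection{Comparison of the virtual classes.}
We can now prove Proposition~\ref{flop}. Let $\MM^\pm_{d,B}$ be defined
in the same way as $\MM_d^\pm$, but for the whole family
$(\Y^\pm)_b^{\tw}$, and restricted to the maps lying over $\N$. Such a
stable map consists of a section and of trees contracted by $\pi^\pm$.
So there is a natural map
$$
\MM^\pm_{d,B}\longrightarrow W^\pm .
$$
It is proper by Gromov compactness, since $\LL^{\pm1}$ is ample
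relative to $\pi^\pm$.

The relative obstruction theory of stable maps gives a virtual class
of complex dimension $N$ in the equivariant Borel--Moore homology of
$\MM^\pm_{d,B}$ (\cite{BF}; for families of complex manifolds see also
\cite{Pa}). We use two of its properties. Its Gysin restriction to
$b=0$ is $[\MM_d^\pm]^{\vir}$, and on the unobstructed locus it is the
fundamental class. Let $\nu^\pm_d\in H^{BM,T}_{2N}(W^\pm)$ be its
direct image.

No contracted tree can be attached to a section that lies in
$\X_{\reg}$. Hence $\nu^\pm_d$ restricts to the class $[\N^\circ_d]$ on
$\N^\circ$. By Lemma~\ref{dimension}, this property determines
$\nu_d^\pm$ uniquely. In particular, $\nu_d^\pm=0$ for all but finitely
many $d$.

Let $\mathbb D_\N$ be the dualizing complex. Verdier duality, proper
base change and \eqref{ic} give isomorphisms
$$
H^{BM,T}_{2N}(W^\pm)=\Hom_T\bigl(Rp^\pm_*\R,\mathbb D_\N[-2N]\bigr)
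=\Hom_T\bigl(\epsilon^*IC_{\X^3},\mathbb D_\N[-2N]\bigr),
$$
compatible with restriction to $\N^\circ$. By uniqueness, $\nu_d^+$ and
$\nu_d^-$ correspond to the same morphism on the right. A class
$a\in IH_T^i(\X^3)$ is a morphism $\R\to IC_{\X^3}[i]$, and the
composition of $\epsilon^*a$ with $\nu_d^\pm$ is the class
$p^\pm_*(a\cap\nu_d^\pm)$. Therefore
$$
p^+_*(a\cap\nu_d^+)=p^-_*(a\cap\nu_d^-)\quad\text{in }H^{BM,T}_*(\N).
$$
Restrict this equality to $b=0$, and localize to the only fixed point
of $\N_0$. The two sides become the integrals of $a$ over
$[\MM^\pm_d]^{\vir}$. Thus $\Theta^+=\Theta^-$, and this common value
$\Theta$ is a Laurent polynomial in $q$.

Since the Seidel elements are invertible, \eqref{seidel} shows that the
bilinear form $\Theta(\cdot,\cdot,1)$ is non-degenerate. It also shows
that both products satisfy the linear equations
$$
\Theta(a_1*a_2,a_3,1)=\Theta(a_1,a_2,a_3)\qquad\text{for all }a_3 .
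$$
These equations have a unique solution, and it is defined over
$\R(q)$. This proves Proposition~\ref{flop}.\qed

\section{Nilpotents and rational curves}

\subsection{From positivity to reducedness.}
We now combine the last two sections.

\begin{prop}\label{reduced}
The algebra $(\VV[[q]],*^+)$ has no non-zero nilpotent elements.
\end{prop}

\begin{proof}
The map $c$ identifies $\Y^-$ with the complex conjugate of the
$T$-variety $\Y^+$, and it changes the sign of the $\LL$-degree of a
curve. Complex conjugation multiplies the orientation of a cycle of
complex dimension $j$ by $(-1)^j$. Hence the operators $(-1)^ic^*$ on
$H_T^{2i}$ identify the Gromov--Witten invariants of $\Y^-$ with those
of $\Y^+$. By Proposition~\ref{flop}, this gives an identity of
rational functions
$$
\iota(a*_qb)=\iota(a)*_{1/q}\iota(b).
$$

Fix $q\in\C$ with $|q|=1$ which is not a pole, and consider the algebra
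$(\VV\otimes\C,*_q)$. The structure constants lie in $\R(q)$, and
$\bar q=1/q$. Therefore $a\mapsto a^\dagger=\iota(\bar a)$ is an
antilinear involution of this algebra. The Hermitian form
$\langle a,b\rangle=(a,b^\dagger)$ is positive definite by
Proposition~\ref{hr}. By the Frobenius property, multiplication by
$a^\dagger$ is adjoint to multiplication by $a$. Since the algebra is
commutative, all multiplication operators are normal. So a nilpotent
element is zero.

The discriminant of the trace form of $*_q$ is thus a non-zero rational
function of $q$. Hence the algebra is reduced over $\R((q))$.
\end{proof}

\subsection{From rational quotients to nilpotents.}
Let $F_\alpha$ be the connected components of the fixed locus $\Y^T$.
They are smooth projective subvarieties of $F$. Restriction identifies
$\VV$ with $\bigoplus_\alpha H^*(F_\alpha)$.

\begin{prop}\label{nilpotent}
If some $F_\alpha$ is not rationally connected, then there exists a
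non-zero $a\in\VV[[q]]$ with $a*^+a=0$.
\end{prop}

\begin{proof}
We compute the three-point invariants of $\Y$ by virtual localization
(\cite{GP}). The domain of a $T$-fixed stable map with three marked
points has a unique component which survives stabilization to
$\overline M_{0,3}$. This component has at least three special points,
so it is fixed pointwise. Let $C_0$ be the largest connected pointwise
fixed subcurve containing it. Then $C_0$ is a stable map to some
$F_\alpha$.

The rest of the domain consists of trees of positive degree, each
carrying at most one marked point. Each tree is attached to $C_0$ at a
point where its tangent line has non-zero weight, so this node cannot
be smoothed within the fixed locus. The fixed locus, its virtual class
and its virtual normal bundle therefore split along these nodes.
Integrating over the moduli of a tree, together with the factor for
smoothing its node, leaves an insertion on $C_0$. This insertion is a
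power series in the cotangent class $\psi$ with coefficients in
$qH^*(F_\alpha)[[q]]$.

Let $t_\alpha(\psi)$ be the total insertion from the unmarked trees.
For $a\in\VV[[q]]$, let
$a_\alpha(\psi)=\sum_{j\ge0}a_{\alpha,j}\psi^j$ be the sum of
$a|_{F_\alpha}$ and of the insertions from all trees carrying the class
$a$. Then
\begin{equation}\label{vertex}
(a*^+b,e)=\sum_\alpha
\lla a_\alpha(\psi),b_\alpha(\psi),e_\alpha(\psi)\rra_\alpha .
\end{equation}
Here the double bracket is the generating series of the genus zero
descendant invariants of $F_\alpha$, twisted by the inverse equivariant
Euler class of the normal bundle, with any number of additional
insertions of $t_\alpha(\psi)$.

These series satisfy the topological recursion relation
$$
\lla x\psi^{j+1},y,z\rra_\alpha=
\sum_i\lla x\psi^j,\phi_i\rra_\alpha\,\lla\phi^i,y,z\rra_\alpha ,
$$
where $\phi_i$ and $\phi^i$ are dual bases of $H^*(F_\alpha)$ for the
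twisted pairing, and $y,z$ may contain descendants. Consequently, we
may replace $a_\alpha(\psi)$ in \eqref{vertex} with the class
$$
\Psi_\alpha(a)=a_{\alpha,0}+\sum_{i,\,j\ge0}
\lla a_{\alpha,j+1}\psi^j,\phi_i\rra_\alpha\,\phi^i
\ \in\ H^*(F_\alpha)[[q]],
$$
and similarly for $b$. The map $\Psi=(\Psi_\alpha)$ is $\R[[q]]$-linear
and reduces to the restriction map modulo $q$. So it is an isomorphism.

Now let $F_\beta$ be a component which is not rationally connected.
Its maximal rationally connected fibration is proper over an open
subset of a base of positive dimension, and a rational curve which
meets a very general fiber is contained in that fiber
(\cite[IV.5]{Ko1}). Let $G$ and $G'$ be two distinct very general
fibers. They have the same class $\gamma\in H^*(F_\beta)$, and
$\gamma\neq0$. No stable map of genus zero to $F_\beta$ meets both $G$
and $G'$. Hence $\ev_1^*\gamma\cup\ev_2^*\gamma=0$ on every moduli
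space of such maps.

Choose $a$ with $\Psi_\beta(a)=\gamma$ and $\Psi_\alpha(a)=0$ for
$\alpha\ne\beta$. Then $a\ne0$, and for every $e$ we have
$$
(a*^+a,e)=\lla\gamma,\gamma,e_\beta(\psi)\rra_\beta=0 .
$$
Since the pairing is non-degenerate, $a*^+a=0$.
\end{proof}

\subsection{End of the proof.}
By Propositions~\ref{reduced} and \ref{nilpotent}, every $F_\alpha$ is
rationally connected. The fiber $F$ is the set of points $y\in\Y$ for
which $\lim_{t\to\infty}ty$ exists. By the theorem of
Bia{\l}ynicki-Birula, the points whose limit lies in $F_\alpha$ form a
Zariski locally trivial bundle of affine spaces over $F_\alpha$. Every
irreducible component of $F$ is the closure of one of these finitely
many bundles. It is therefore birational to the product of some
$F_\alpha$ and an affine space, and so it is rationally connected.
Together with Lemma~\ref{conical}, this proves
Theorem~\ref{main}.\qed

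\end{document}
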